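\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\cG}{{\mathcal G}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\tsr}{\operatorname{tsr}}
\newcommand{\Lg}{\operatorname{Lg}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\de}{\delta}
\newcommand{\vep}{\varepsilon}
\newcommand{\vph}{\varphi}
\newcommand{\ot}{\otimes}
\newcommand{\wtil}[1]{\widetilde{#1}}
\newcommand{\sbm}[1]{\left[\begin{smallmatrix} #1\end{smallmatrix}\right]}
\newcommand{\ands}{\quad\mbox{and}\quad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Stable rank grows by at most one over a square, and is subadditive
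when one tensor factor is type I or ASH}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Tensoring a $C^*$-algebra $B$ with $C(X)$ is known to raise its stable rank by at most $\dim X$, whereas the commutative case suggests half of that. We prove the sharp estimate $\tsr(C(X)\ot B)\leq\tsr(B)+\lceil\frac12\dim X\rceil$ for every $C^*$-algebra $B$, which answers a question of Rieffel from 1983. We also prove that if $A$ is of type I or approximately subhomogeneous, and $A$ and $B$ have finite stable rank and no representations of small dimension, then $\tsr(A\ot B)\leq2$. Together these results give Rieffel's product inequality $\tsr(A\ot B)\leq\tsr(A)+\tsr(B)$ for every $A$ that is of type I or approximately subhomogeneous, with no condition on $B$.
\end{abstract}

\section{Introduction}

The subject of this paper is a pair of questions on the stable rank of tensor products that go back to Rieffel \cite[Questions 1.8 and 7.3]{R83}, see also \cite{NOP01}. Throughout, algebra means $C^*$-algebra, ideals are closed and two-sided, and $\ot$ is the minimal tensor product. We write $M(D)$ for the multiplier algebra of $D$ and $\wtil D$ for $D+\mathbb C1\subset M(D)$. Elements of $D^m$ are columns, $I=[0,1]$, and $\dim$ is covering dimension.

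We need the following notions.

\begin{definition}\label{D:basic}
Let $A$ be an algebra.
\begin{itemize}
\item[(i)] The {\em stable rank} $\tsr(A)$ is the least $m$ for which the set $\Lg_m(\wtil A)$ of left invertible columns is dense in $\wtil A^m$. It is $\infty$ if there is no such $m$.

\item[(ii)] $A$ is {\em subhomogeneous} if the dimensions of its irreducible representations have a finite upper bound. It is {\em locally subhomogeneous} if each finite subset of $A$ can be approximated arbitrarily well from a subhomogeneous subalgebra.

\item[(iii)] We call $A$ {\em admissible} if it has a composition series, possibly transfinite, whose successive quotients are locally subhomogeneous.
\end{itemize}
\end{definition}

Approximately subhomogeneous (ASH) algebras, that is, inductive limits of subhomogeneous algebras, are admissible. So are all algebras of type I, see Section \ref{S:review}.

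For a compact Hausdorff space $X$ one has $\tsr(C(X))=\lfloor\frac12\dim X\rfloor+1$, so stable rank counts complex dimensions. In view of the product theorem of dimension theory, one is led to ask whether
\begin{equation}\label{Q1}
\tsr(C(I^2)\ot B)\leq\tsr(B)+1
\end{equation}
and whether
\begin{equation}\label{Q2}
\tsr(A\ot B)\leq\tsr(A)+\tsr(B).
\end{equation}
Rieffel showed that one real dimension raises the stable rank by at most one \cite[Corollary 7.2]{R83}. Nagisa, Osaka and Phillips \cite[Theorem 1.13]{NOP01} extended this to $\tsr(C(X)\ot B)\leq\tsr(B)+\dim X$. To our knowledge this has remained the best estimate for general $B$. It is too weak by a factor of two for \eqref{Q1}, and it leaves \eqref{Q2} open already for $A=C(I^3)$. More is known for special algebras. When both factors are subhomogeneous, \eqref{Q1} and \eqref{Q2} follow from Brown's formula \cite[Theorem 3.9]{B16}. Nistor \cite{N86} treated tensor products of extensions of the compact operators by commutative algebras. Osaka \cite{O08} proved that $\tsr(A\ot B)\leq 2$ when $B$ is unital with finite stable rank and $A$ is a simple unital AH algebra with real rank zero and slow dimension growth. In the other direction, \eqref{Q2} needs some hypothesis: a recent preprint on quasitraces \cite{OAI26} leads quickly to a counterexample, as we explain in Example \ref{E:counter}.

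We prove \eqref{Q1} for all algebras, and \eqref{Q2} in the following generality.

\begin{theorem}\label{T:main}
Let $A$ be an admissible algebra, for instance one that is of type I or ASH, and let $B$ be any algebra. Then $\tsr(A\ot B)\leq\tsr(A)+\tsr(B)$.
\end{theorem}

Equality holds for $A=C(I^{2s-1})$ and $B=C(I^{2t-1})$, which have stable ranks $s$ and $t$. Theorem \ref{T:main} is proved in Section \ref{S:MT}, by separating the representations of small dimension from the others. Each of the two parts requires a theorem of its own.

The first of these contains \eqref{Q1}. Its proof occupies Section \ref{S:comm}.

\begin{theorem}\label{T:comm}
For every compact Hausdorff space $X$ and every algebra $B$,
\[
\tsr(C(X)\ot B)\leq\tsr(B)+\left\lceil\tfrac12\dim X\right\rceil .
\]
\end{theorem}

As a consequence, the homotopy groups of $\GL_n(B)$ are given by $K$-theory in a range that grows like $2n$, as in Bott's theorem for $B=\mathbb C$; see Corollary \ref{C:homotopy}.

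The second theorem, proved in Section \ref{S:large}, shows that far more than \eqref{Q2} is true in the absence of small representations.

\begin{theorem}\label{T:large}
Let $A$ be admissible and $B$ arbitrary, with finite stable ranks $s$ and $t$. Assume all irreducible representations of $A$ and of $B$ have dimension at least $10st$. Then $\tsr(A\ot B)\leq2$.
\end{theorem}

No restriction on dimension growth is involved. For instance, Villadsen \cite{V99} constructed simple AH algebras of every finite stable rank, and the tensor product of any two of them has stable rank at most two.

Our method comes from the work of ter Horst and Ran \cite{HR13} on Schur coupling. In the proof of their Theorem 1.4 they need an operator $Y$ that makes an expression $E_{21}+E_{22}Y$ invertible, and they find it by replacing an auxiliary operator with a nearby invertible one and dividing by the latter. We solve a problem of the same shape, namely to make $1+z+Yh$ invertible after a small change in $z$. Approximation and division do this when $z$ factors through a suitably small element. A group invariance then allows us to add up any number of such $z$ without enlarging $h$ (Proposition \ref{P:core}). Small projections were used earlier to bound stable ranks in \cite{Bl04,O08}. Our treatment of extensions follows \cite[Theorem 4.11]{R83}, and the use of $C(I)\ot D$ to control connectedness is taken from \cite{N86}.

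\section{Review of the known results}\label{S:review}

Here we collect the facts from the literature on which the proofs rest. The first group consists of permanence properties. Parts (a)--(c) are in \cite[Theorems 4.3, 4.4, 5.1 and 6.1]{R83}, and (d) is \cite[Theorem 2.12]{BP09}, see also \cite[2.3]{B16}.

\begin{theorem}\label{T:perm}
Let $D$ be an algebra.
\begin{itemize}
\item[(a)] Ideals and quotients of $D$ have stable rank at most $\tsr(D)$.
\item[(b)] If $D$ is the closure of a directed union of subalgebras of stable rank at most $m$, then $\tsr(D)\leq m$.
\item[(c)] For unital $D$ one has $\tsr(M_j(D))=\lceil(\tsr(D)-1)/j\rceil+1$.
\item[(d)] If the primitive ideal space of $D$ is a countable union of closed sets, then $\tsr(D)$ is the supremum of the stable ranks of the corresponding quotients.
\end{itemize}
\end{theorem}

An algebra is {\em $j$-homogeneous} if all its irreducible representations have dimension $j$. It then consists of the sections vanishing at infinity of a locally trivial $M_j$-bundle over its spectrum, which is locally compact Hausdorff \cite{F61}. A subhomogeneous algebra $C$ has a finite chain of ideals whose successive quotients are homogeneous, one for each dimension $j$ that occurs. We call these the {\em homogeneous parts} of $C$. Let $d_j(C)$ be the supremum of $\dim X$ over the compact subsets $X$ of the spectrum of the $j$-homogeneous part, with $d_j(C)=0$ if there is no such part. Part (a) of the next theorem restates \cite[Theorem 3.9]{B16}, and (b) is from \cite{NW06}.

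\begin{theorem}\label{T:subhom}
Let $C$ be subhomogeneous.
\begin{itemize}
\item[(a)] $\tsr(C)\leq s$ if and only if $d_j(C)\leq 2j(s-1)+1$ for all $j$.
\item[(b)] If $C$ is finitely generated, then $d_j(C)<\infty$ for all $j$.
\end{itemize}
\end{theorem}

An algebra of type I has a composition series with quotients of continuous trace \cite[Section 6.2]{P79}. In an algebra of continuous trace, the hereditary subalgebra generated by $(a-\vep)_+$ is subhomogeneous for every $a\geq0$ and $\vep>0$. Hence algebras of type I are admissible. Admissible algebras are nuclear, and so are their ideals and quotients. Every tensor product in our proofs has a nuclear factor, so that short exact sequences and composition series are preserved when we tensor them.

Next we recall how an algebra is divided according to the size of its representations. Let $D_{(k)}$ be the intersection of the kernels of the irreducible representations of $D$ of dimension less than $k$. Then $D/D_{(k)}$ is subhomogeneous, and the irreducible representations of $D_{(k)}$ have dimension at least $k$. Put $CM_k=C_0((0,1])\ot M_k$ and $g(\tau)=\max(2\tau-1,0)$. With a $*$-homomorphism $\vph:CM_k\to D$ we associate the elements
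\begin{equation}\label{cone}
a_\vph=\vph(g^2\ot e_{11}),\quad v_i=\vph(g\ot e_{i1}),\quad\mbox{so that}\quad
v_i^*v_{i'}=\de_{ii'}\,a_\vph\quad(1\leq i,i'\leq k).
\end{equation}
The following lemma is standard; part (a) is a form of Glimm's lemma.

\begin{lemma}\label{L:cone}
\begin{itemize}
\item[(a)] The elements $a_\vph$, for $\vph:CM_k\to D$, generate $D_{(k)}$ as an ideal.
\item[(b)] Let $A$ be locally subhomogeneous, $\vph:CM_k\to A$ a $*$-homomorphism, $F\subset A$ finite and $\vep>0$. Then there are a finitely generated subhomogeneous subalgebra $A_0\subset A$ and a $*$-homomorphism $\psi:CM_k\to A_0$ such that $F$ lies within $\vep$ of $A_0$ and $\|a_\vph-a_\psi\|<\vep$.
\end{itemize}
\end{lemma}

\begin{proof}[\bf Proof.]
We use that $CM_k$ is projective, and therefore given by stable relations \cite{L97}.

By \eqref{cone}, a representation of dimension less than $k$ annihilates every $a_\vph$. Let $\pi$ be irreducible of dimension at least $k$. By Kadison's transitivity theorem, some subalgebra of $D$ leaves a $k$-dimensional subspace invariant and acts on it as $M_k$. Lift the evaluation $CM_k\to M_k$ at $1$ to a $*$-homomorphism $\vph$ into this subalgebra. Then $\pi(a_\vph)\neq0$, which proves (a).

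For (b), choose a subhomogeneous subalgebra that nearly contains $F$ and the images of the generators of $CM_k$. Stability of the relations gives $\psi$. Let $A_0$ be generated by the range of $\psi$ and by approximants of the elements of $F$.
\end{proof}

Finally, two elements of a unital algebra are {\em Schur coupled} if they are the two Schur complements of a $2\times2$ matrix with invertible diagonal entries \cite{HR13}. In that case one is invertible if and only if the other is. We need this for $1+ST$ and $1+TS$, which are coupled through $\sbm{1&-S\\T&1}$.

\section{Proof of Theorem \ref{T:comm}}\label{S:comm}

For an algebra $D$, let $\cG(D)$ be the connected component of $1$ in the group of invertible elements of $1+D\subset M(D)$. It is generated by the exponentials of elements of $D$. Hence $\cG(D)$ maps onto $\cG(D/J)$ for every ideal $J$.

\begin{definition}\label{D:complete}
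Let $h\in M(D)$ be self-adjoint.
\begin{itemize}
\item[(i)] We say that $h$ {\em completes} $D$ if $\cG(D)+Dh$ is dense in $1+D$.
\item[(ii)] We say that $h$ {\em detects} an element $c\in D$ if for all $x\in D$ and $\vep>0$ there are $x'\in D$ and $\ell\in M(D)$ with
\begin{equation}\label{detect}
\|x'-xc\|<\vep\ands\|\ell hx'-c\|<\vep .
\end{equation}
\end{itemize}
\end{definition}

A multiplier of $D$ induces multipliers of the ideals of $D$ and of their quotients, and we use the same symbol for these. The next proposition is the basis of all our estimates.

\begin{proposition}\label{P:core}
If the elements detected by $h$ generate $D$ as an ideal, then $h$ completes $D$.
\end{proposition}

\begin{proof}[\bf Proof.]
Let $\Omega$ be the closure of $\cG(D)+Dh$. Then
\begin{equation}\label{invariance}
1\in\Omega,\qquad \cG(D)\Omega\subset\Omega,\qquad \Omega+Dh\subset\Omega .
\end{equation}
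Let $c$ be detected by $h$ and let $x,w\in D$. We first show that $1+xcw\in\Omega$. Take $x'$ and $\ell$ as in \eqref{detect}, and set $S=x'w$ and $T=1-x\ell h$. Then
\[
TS=(x'-xc)w+x(c-\ell hx')w,
\]
so $\|TS\|<1$ if $\vep$ is small. For $0\leq\tau\leq1$ the element $1+\tau ST\in1+D$ is Schur coupled to the invertible element $1+\tau TS$, and so it is invertible. Thus $1+ST\in\cG(D)$, and
\[
1+x'w=(1+ST)+(Sx\ell)h\in\Omega .
\]
Letting $\vep\to0$ gives $1+xcw\in\Omega$.

Now let $G\in\cG(D)$ and $Y\in D$. Applying what we just proved to $G^{-1}x$ in place of $x$, and using \eqref{invariance}, we obtain
\[
G+Yh+xcw=G\big(1+(G^{-1}x)cw\big)+Yh\in\Omega .
\]
Hence $\Omega+xcw\subset\Omega$. Finite sums of elements $xcw$, with $c$ detected by $h$, are dense in $D$. Since $1\in\Omega$, it follows that $\Omega=1+D$.
\end{proof}

\begin{lemma}\label{L:series}
If $h$ completes each successive quotient in a composition series of $D$, then $h$ completes $D$.
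\end{lemma}

\begin{proof}[\bf Proof.]
Let $\Omega$ be as above. If $h$ completes an ideal $J$, then $1+J\subset\Omega$. As $\Omega$ is closed, this takes care of limit ordinals. It remains to treat the case that $h$ completes $J$ and $D/J$. By lifting from $D/J$, any element of $1+D$ can be approximated by elements $G+Yh+z$ with $G\in\cG(D)$, $Y\in D$ and $z\in J$. Such an element equals $G(1+G^{-1}z)+Yh$, which lies in $\Omega$ by \eqref{invariance}.
\end{proof}

Detected elements will come from the next lemma. It is a noncommutative version of the general position argument of classical dimension theory.

\begin{lemma}\label{L:genpos}
Let $B$ be unital with $\tsr(B)\leq t$, and let $X$ be compact Hausdorff with $\dim X\leq d$. Let $c\in B$, and assume there are
\begin{equation}\label{small}
V_0,\ldots,V_d\in B^r\quad\mbox{with}\quad V_i^*V_{i'}=\de_{ii'}\,c .
\end{equation}
Let $\cE$ be the closure of $B^{rt}c$. Then for all $x\in C(X,B^{rt})$ and $\vep>0$ there are $x'\in C(X,\cE)$ and a row $\ell$ over $C(X,B)$ with $\|x'-xc\|<\vep$ and $\|\ell x'-c\|<\vep$.
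\end{lemma}

\begin{proof}[\bf Proof.]
Since $\dim X\leq d$, there are $\xi_1,\ldots,\xi_N\in\cE$ and a partition of unity $f_1,\ldots,f_N$ on $X$, with at most $d+1$ of the functions nonzero at any point, such that $\|xc-\sum_\alpha f_\alpha\xi_\alpha\|<\vep/2$.

For $\sigma\subset\{1,\ldots,N\}$ with at most $d+1$ elements, let $U_\sigma$ be the set of all $(\zeta_\alpha)\in\cE^N$ for which some row $\ell_\sigma$ over $B$ satisfies
\[
\|\ell_\sigma\zeta_\alpha-c\|<\vep\quad\mbox{for all }\alpha\in\sigma .
\]
This set is open. To see that it is dense, it suffices to approximate tuples of the form $(x_\alpha c)$ with $x_\alpha\in B^{rt}$. Choose an injection $\alpha\mapsto i(\alpha)$ of $\sigma$ into $\{0,\ldots,d\}$, and consider the $rt\times r$ matrix
\[
W=\sum_{\alpha\in\sigma}x_\alpha V_{i(\alpha)}^*,\quad\mbox{which satisfies}\quad WV_{i(\alpha)}=x_\alpha c\quad(\alpha\in\sigma).
\]
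By Theorem \ref{T:perm}(c) we have $\tsr(M_r(B))\leq t$. So there is a matrix $W'$, as close to $W$ as we wish, that has a left inverse $L$. For $\alpha\in\sigma$ replace $x_\alpha c$ by $\zeta_\alpha=W'V_{i(\alpha)}$. This lies in $\cE$, because $V_i^*V_i=c$ implies that $V_i$ is in the closure of $B^rc$. The row $\ell_\sigma=(V_0+\cdots+V_d)^*L$ satisfies $\ell_\sigma\zeta_\alpha=c$ for all $\alpha\in\sigma$. Hence $U_\sigma$ is dense.

We can therefore choose $(\zeta_\alpha)$ in the intersection of the finitely many sets $U_\sigma$, with $\|\zeta_\alpha-\xi_\alpha\|<\vep/2$ for all $\alpha$. Put $x'=\sum_\alpha f_\alpha\zeta_\alpha$. Then $\|x'-xc\|<\vep$. If $p\in X$ and $\sigma=\{\alpha: f_\alpha(p)\neq0\}$, then $\|\ell_\sigma x'(p)-c\|<\vep$ by convexity. So the open sets $\{p:\|\ell_\sigma x'(p)-c\|<\vep\}$ cover $X$. With a partition of unity $(\chi_\sigma)$ subordinate to this cover, the row $\ell=\sum_\sigma\chi_\sigma\ell_\sigma$ has the required property.
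\end{proof}

We combine the preceding results in a form that will be used three times.

\begin{proposition}\label{P:homog}
Let $C$ be $j$-homogeneous with $d_j(C)\leq d$, let $B$ be unital with $\tsr(B)\leq t$, and let $r\geq1$. Let $J$ be an ideal of $B$ and let $h\in M(C)\ot B$ be self-adjoint. Assume that
\begin{itemize}
\item[(i)] $J$ is generated as an ideal by elements $c$ that satisfy \eqref{small};
\item[(ii)] for each irreducible representation $\pi$ of $C$ there are matrices $R$ and $S$ over $B$ with $R\,h(\pi)\,S=1_{rt}$, where $h(\pi)=(\pi\ot{\rm id})(h)\in M_j(B)$.
\end{itemize}
Then $h$ completes $C\ot J$.
\end{proposition}

\begin{proof}[\bf Proof.]
Fix $\pi$, $R$, $S$ as in (ii) and $c$ as in (i). Let $X$ be a compact neighborhood of $\pi$ over which the bundle of $C$ is trivial. Over $X$ we view $h$ as a continuous function with values in $M_j(B)$. After shrinking $X$, the matrix $Rh(p)S$ is invertible for all $p\in X$. Replacing $R$ by the function $p\mapsto(Rh(p)S)^{-1}R$, we get $RhS=1_{rt}$ on $X$. Choose continuous functions $\chi,\chi'$ with values in $[0,1]$, supported in the interior of $X$, such that $\chi(\pi)=1$ and $\chi'\chi=\chi$.

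As $\pi$ and $c$ vary, the elements $\chi e_{11}\ot c$ generate $C\ot J$ as an ideal. By Proposition \ref{P:core} it is enough to show that $h$ detects them. Let $x\in C\ot J$, and let $x_1\in C(X,J^j)$ be its first column over $X$. Lemma \ref{L:genpos}, applied to $Rhx_1$, gives $x''\in C(X,J^{rt})$ and a row $\ell_1$ with
\[
\|x''-Rhx_1c\|<\vep\ands\|\ell_1x''-c\|<\vep .
\]
Set $x_1'=x_1c+S(x''-Rhx_1c)$. Then $\|x_1'-x_1c\|\leq\|S\|\vep$ and $Rhx_1'=x''$. Let $x'\in C\ot J$ have first column $\chi x_1'$, let $\ell\in C\ot B$ have first row $\chi'\ell_1R$, and let all other entries of both be zero. Then
\[
\|x'-x(\chi e_{11}\ot c)\|\leq\|S\|\vep\ands\|\ell hx'-\chi e_{11}\ot c\|<\vep .
\]
Since $\vep$ was arbitrary, $h$ detects $\chi e_{11}\ot c$.
\end{proof}

To relate this to stable rank, let $m\geq2$, and say that $D$ has {\em property $(P_m)$} if $1-e_{11}$ completes $M_m(D)$. Adding a left multiple of $1-e_{11}$ changes all columns but the first at will. So $(P_m)$ says that the orbit of the first unit column $e_1$ under $\cG(M_m(D))$ is dense in $e_1+D^m$.

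\begin{lemma}\label{L:P}
\begin{itemize}
\item[(a)] Property $(P_m)$ implies $\tsr(D)\leq m$. It holds for $D$ if it holds for the successive quotients in a composition series of $D$.
\item[(b)] A unital algebra $D$ has $(P_m)$ if and only if $\Lg_m(D)$ is dense and connected.
\item[(c)] If $\tsr(C(I)\ot D)\leq m$, then $D$ has $(P_m)$.
\end{itemize}
\end{lemma}

\begin{proof}[\bf Proof.]
The orbit of $e_1$ consists of left invertible columns. If $D$ is not unital, the columns in $\wtil D^m$ with nonzero scalar part are dense, and each of them is moved into $e_1+D^m$ by an invertible scalar matrix. Together with Lemma \ref{L:series} this proves (a).

Let $x,x'\in e_1+D^m$, let $\ell$ be a left inverse of $x$, and assume $\|x'-x\|\,\|\ell\|<1$. Then $1+(x'-x)\ell$ belongs to $\cG(M_m(D))$ and maps $x$ to $x'$. So the orbits of left invertible columns are open in $e_1+D^m$. Being connected, they are the components of the set of left invertible columns in $e_1+D^m$. This gives (b).

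For (c), let $x\in e_1+D^m$. The segment from $e_1$ to $x$ is an element of $e_1+(C(I)\ot D)^m$. Approximate it by a left invertible column. If $D$ is not unital, multiply by a scalar matrix close to $1$ to make the scalar part equal to $e_1$ again. The result is a path of left invertible columns in $e_1+D^m$ that begins near $e_1$ and ends near $x$. It lies in the orbit of $e_1$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T:comm}.]
By Theorem \ref{T:perm}(a) we may take $B$ unital. We may also assume that $t=\tsr(B)$ and $\dim X$ are finite.

We begin with $X=I^2$. Put $J=B_{(3)}$ and $B_0=B/J$. Apply Proposition \ref{P:homog} with
\[
C=C(I^2)\ot M_{t+1},\qquad d=2,\qquad r=1,\qquad h=1-e_{11}.
\]
Condition (i) holds by Lemma \ref{L:cone}(a) and \eqref{cone}, and (ii) holds because $h$ is a scalar projection of rank $t$. Thus $C(I^2)\ot J$ has $(P_{t+1})$.

The algebra $B_0$ is subhomogeneous with $\tsr(B_0)\leq t$. By Theorem \ref{T:subhom}(a) and the product theorem for covering dimension,
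\[
d_j(C(I^2)\ot B_0)\leq d_j(B_0)+2\leq 2j(t-1)+3\leq 2jt+1 .
\]
Hence $\tsr(C(I^2)\ot B_0)\leq t+1$, and the same bound holds for the quotient $C(I)\ot B_0$. By Lemma \ref{L:P}(b) and (c), the open set $\Lg_{t+1}(B_0)$ is path connected. Since $I^2$ is contractible,
\[
\Lg_{t+1}(C(I^2)\ot B_0)=C(I^2,\Lg_{t+1}(B_0))
\]
is connected as well. So $C(I^2)\ot B_0$ has $(P_{t+1})$, by Lemma \ref{L:P}(b). Now Lemma \ref{L:P}(a) yields \eqref{Q1}.

For general $X$ put $q=\lceil\frac12\dim X\rceil$. Applying \eqref{Q1} $q$ times gives $\tsr(C(I^{2q})\ot B)\leq t+q$. By Theorem \ref{T:perm}(a) and (d), we get $\tsr(C(K)\ot B)\leq t+q$ for every finite simplicial complex $K$ of dimension at most $2q$. A partition of unity with at most $2q+1$ functions nonzero at each point shows that any $x\in C(X,B^{t+q})$ can be approximated by functions $y\circ\kappa$, where $\kappa:X\to K$ is a continuous map into such a complex and $y\in C(K,B^{t+q})$. Approximating $y$ by a left invertible column and composing with $\kappa$ finishes the proof.
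\end{proof}

The following corollary is the form in which Theorem \ref{T:comm} enters the proof of Theorem \ref{T:main}.

\begin{corollary}\label{C:subhom}
Let $A$ be subhomogeneous and $B$ arbitrary, with $\tsr(A)\leq s$ and $\tsr(B)\leq t$. Then $A\ot B$ has $(P_{s+t})$.
\end{corollary}

\begin{proof}[\bf Proof.]
By Lemma \ref{L:P}(a) we may assume that $A$ is $j$-homogeneous. By Lemma \ref{L:P}(c) it suffices to prove $\tsr(C(I)\ot A\ot B)\leq s+t$. For this we may take $B$ unital and the spectrum of $A$ $\sigma$-compact, by Theorem \ref{T:perm}(a) and (b). The spectrum is then a countable union of compact sets $X$ over which the bundle is trivial. By Theorem \ref{T:perm}(d) we need only consider the algebras $M_j(C(I\times X)\ot B)$. Theorem \ref{T:subhom}(a) gives $\dim(I\times X)\leq2j(s-1)+2$. Hence, by Theorems \ref{T:comm} and \ref{T:perm}(c),
\[
\tsr\big(M_j(C(I\times X)\ot B)\big)\leq\left\lceil\frac{t+j(s-1)}{j}\right\rceil+1=s+\left\lceil\frac tj\right\rceil\leq s+t .\qedhere
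\]
\end{proof}

We end this section with an application to homotopy groups. The general stabilization results in \cite{CL86,R87} require $n$ to grow like $k$; we need only half of that.

\begin{corollary}\label{C:homotopy}
Let $B$ be unital and $k\geq0$. The natural map $\pi_k(\GL_n(B))\to K_{k+1}(B)$ is an isomorphism whenever $n\geq\tsr(B)+k/2$.
\end{corollary}

\begin{proof}[\bf Proof.]
Let $m\geq n+1$ and $0\leq i\leq k+1$. Theorem \ref{T:comm} gives $\tsr(C(I\times S^i)\ot B)\leq m$. By Lemma \ref{L:P}(b) and (c), the space $C(S^i,\Lg_m(B))$ is connected. So $\Lg_m(B)$ is $(k+1)$-connected. Taking the last column defines a fibration $\GL_m(B)\to\Lg_m(B)$ whose fibre deformation retracts onto $\GL_{m-1}(B)$, see \cite{CL86}. Therefore $\pi_k(\GL_{m-1}(B))\to\pi_k(\GL_m(B))$ is an isomorphism for all $m\geq n+1$. The limit of these groups is $K_{k+1}(B)$, by Bott periodicity.
\end{proof}

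The range is sharp. For $B=C(S^{2t-1})$, $n\geq\max(t,2)$ and $k=2(n-t)+1$, the group $\pi_k(\GL_n(B))$ contains $\pi_{2n}(U(n))=\mathbb Z/n!$, while $K_{k+1}(B)$ is torsion free.

\section{Proof of Theorem \ref{T:large}}\label{S:large}

Corollary \ref{C:subhom} does not pass directly to locally subhomogeneous algebras $A$, because the approximating subalgebras $A_0$ may have much larger stable rank than $A$. We shall make two perturbations instead. One takes place in $A_0\ot B_{(n)}$, with $n$ depending on $A_0$, and uses the stable rank of $B$. The other takes place in $A\ot(B/B_{(n)})$ and also uses the stable rank of $A$. The following lemma allows us to give them orthogonal ranges.

\begin{lemma}\label{L:orth}
Assume $h$ completes $D$. Let $v,w\in D$ be contractions with
\[
v^*v=w^*w=c,\qquad v^*w=0,\qquad hv=hw=0 .
\]
Then for all $x\in M(D)$ and $\eta>0$ there is a contraction $y\in vD+wD+hD$ with $\|y^*y-c\|<\eta$ and $\|y^*xc\|<\eta$.
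\end{lemma}

\begin{proof}[\bf Proof.]
Fix $\de>0$ with $\de<\eta$ and $\sqrt\de<\eta$. Put $z=(x-v(c+\de)^{-1})v^*\in D$. Then $zw=0$, and
\[
\|(1+z)v-xc\|=\|\de v(c+\de)^{-1}\|\leq\sqrt\de<\eta .
\]
Because $h$ completes $D$, there are $e,Y\in D$, with $\|e\|$ as small as we please, such that $1+e+z+Yh$ is invertible. Multiplying by $(1+e)^{-1}$, we see that
\[
G=1+(1+e)^{-1}(z+Yh)
\]
is invertible. We have $Gw=w$ and $Gv=v+(1+e)^{-1}zv$. Hence $\|Gv-xc\|<\eta$ if $e$ is small enough.

Set $\ell=w^*G^{-1}$. Then $\ell Gv=w^*v=0$. The identity $G^{-1}=1-G^{-1}(G-1)$ shows that $\ell\in w^*+Dv^*+Dh$. If $P\in D^{**}$ is the range projection of $w$, then $GP=P$. So $\ell P=w^*$, and therefore $\ell\ell^*\geq\ell P\ell^*=c$. Now define
\[
y=\ell^*(\ell\ell^*+\de)^{-1/2}c^{1/2}\in vD+wD+hD .
\]
Then
\[
0\leq c-y^*y=\de\,c^{1/2}(\ell\ell^*+\de)^{-1}c^{1/2}\leq\de\,c(c+\de)^{-1}\leq\de .
\]
In particular $\|y\|\leq1$. Finally, $y^*Gv=0$ gives $\|y^*xc\|\leq\|xc-Gv\|<\eta$.
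\end{proof}

\begin{proposition}\label{P:large}
Let $A$ be locally subhomogeneous and $B$ arbitrary, with $\tsr(A)\leq s$ and $\tsr(B)\leq t$. Put $k=10st$. Then $A_{(k)}\ot B_{(k)}$ has $(P_m)$ for every $m\geq2$.
\end{proposition}

\begin{proof}[\bf Proof.]
Replacing $B$ by $B_{(k)}$, we assume that $B=B_{(k)}$. Put $D=A_{(k)}\ot B$. By Lemma \ref{L:cone}(a), $D$ is generated as an ideal by the elements $c=a_\vph\ot b$, where $\vph:CM_k\to A$ and $b\in B$ is a positive contraction. We shall prove that $1$ detects each such $c$. By perturbing only the $(2,1)$-entry of a matrix, it then follows that $1-e_{11}$ detects $e_{11}\ot c$ in $M_m(D)$. Proposition \ref{P:core} will thus give $(P_m)$.

Given $x\in A\ot B$ and $\vep>0$, we look for $x'\in D$ and $\ell\in M(D)$ with
\begin{equation}\label{goal}
\|x'-xc\|\leq2\vep\ands\|\ell x'-c\|\leq\vep .
\end{equation}
Small changes in $x$ and $c$ cause small changes in these two norms, regardless of $x'$ and $\ell$. By Lemma \ref{L:cone}(b) we may therefore assume that there is a finitely generated subhomogeneous algebra $A_0\subset A$ that contains the range of $\vph$ and is such that $x\in A_0\ot B$. Write $a=a_\vph$, and let $v_1,\ldots,v_k$ be as in \eqref{cone}. Using Theorem \ref{T:subhom}(b), choose $n\geq k$ with $n>d_j(A_0)$ for all $j$. Below, elements of $\wtil A$ and of $\wtil B$ are also regarded as multipliers of $A\ot B$.

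\smallskip
{\em Step 1: the ideal.} Let $A_1$ be the ideal of $A_0$ generated by $a$, and put
\[
D_1=A_1\ot B_{(n)},\qquad h_1=\sum_{i=3}^{t+2}v_iv_i^* .
\]
We claim that $h_1$ completes $D_1$. An irreducible representation of $A_1$ does not annihilate $a$, so it sends $h_1$ to a matrix of rank at least $t$. Hence Proposition \ref{P:homog} applies to each homogeneous part of $A_1$, with the unital algebra $\wtil B$, the ideal $B_{(n)}$, $d=n-1$ and $r=1$. Condition (i) there is supplied by Lemma \ref{L:cone}(a). The claim follows from Lemma \ref{L:series}.

\smallskip
{\em Step 2: the quotient.} Let $A_2$ be the ideal of $A$ generated by $a$, so that $A_1\subset A_2\subset A_{(k)}$. Let $p=t+4$ and note that $2p\leq k$. With $f(\tau)=\min(2\tau,1)$, put
\[
D_2=A_2\ot(B/B_{(n)}),\qquad
\theta=\sum_{i=1}^{p}\vph(f\ot e_{p+i,\,i}),\qquad h_2=1-\theta^*\theta\in\wtil A .
\]
Since $fg=g$ and $\theta^2=0$, we have
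\begin{equation}\label{h2}
h_2v_i=0\quad(1\leq i\leq p)\ands h_2+\theta^*h_2\theta=1 .
\end{equation}
We claim that $h_2$ completes $D_2$. Let $C$ be a homogeneous part of $B/B_{(n)}$, say $j$-homogeneous. Then $j\geq k$, and $d_j(C)\leq2jt-1$ by Theorem \ref{T:subhom}(a). We apply Proposition \ref{P:homog} to $C$, the unital algebra $\wtil A$ (of stable rank at most $s$) and its ideal $A_2$, with
\[
d=2jt-1\ands r=\lceil 2jt/k\rceil .
\]
Placing one of $v_1,\ldots,v_k$ in one of $r$ coordinates gives $rk\geq d+1$ columns as in \eqref{small} for the generator $a$ of $A_2$. So (i) holds. By \eqref{h2}, the column $S_0=\sbm{1\\ \theta}$ satisfies $S_0^*\,{\rm diag}(h_2,h_2)\,S_0=1$. Moreover,
\[
rs\leq\frac{3jt}{k}\,s=\frac{3j}{10}\leq\left\lfloor\frac j2\right\rfloor .
\]
Thus $rs$ diagonal copies of $S_0$, followed by zero rows, form a $j\times rs$ matrix $S$ with $S^*\,{\rm diag}(h_2,\ldots,h_2)\,S=1_{rs}$. So (ii) holds too. The claim again follows from Lemma \ref{L:series}.

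\smallskip
{\em Step 3: the two perturbations.} Let $\eta>0$. Apply Lemma \ref{L:orth} in $D_2$ to $h_2$ and the images of $v_{t+3}\ot b^{1/2}$, $v_{t+4}\ot b^{1/2}$ and $x$. Lift the resulting element to
\[
y_2\in v_{t+3}(A_2\ot B)+v_{t+4}(A_2\ot B)+h_2(A_2\ot B).
\]
After multiplying on the right by a function of $y_2^*y_2$, we may assume $\|y_2\|\leq1$. Modulo $A_2\ot B_{(n)}$, both $y_2^*y_2-c$ and $y_2^*xc$ have norm less than $\eta$. So we can choose $u$ from an approximate unit of $B_{(n)}$, quasicentral in $B$, such that
\begin{equation}\label{y2}
\|(1-u)(y_2^*y_2-c)\|<\eta,\quad \|(1-u)y_2^*xc\|<\eta,\quad \|c_1-uc\|<\eta ,
\end{equation}
where $b_1=u^{1/2}bu^{1/2}\in B_{(n)}$ and $c_1=a\ot b_1$.

Since $x\in A_0\ot B$, it is a multiplier of $D_1$. Apply Lemma \ref{L:orth} in $D_1$ to $h_1$, $v_1\ot b_1^{1/2}$, $v_2\ot b_1^{1/2}$ and $x$. We obtain a contraction $y_1\in v_1D_1+\cdots+v_{t+2}D_1$ with
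\begin{equation}\label{y1}
\|y_1^*y_1-c_1\|<\eta\ands\|y_1^*xc_1\|<\eta .
\end{equation}
By \eqref{cone} and \eqref{h2} we have $v_i^*y_2=0$ for $i\leq t+2$. Hence $y_1^*y_2=0$.

Now define
\[
x'=xc+\vep(y_1+y_2),\qquad \ell_2=\vep^{-1}(1-u)y_2^*,\qquad \ell_1=\vep^{-1}y_1^*(1-x\ell_2).
\]
These elements lie in $D$, and $\|x'-xc\|\leq2\vep$. Write $O(\eta)$ for an element whose norm is at most $\eta$ times a constant that depends only on $\vep$ and $\|x\|$. By \eqref{y2},
\[
\ell_2x'=\vep^{-1}(1-u)y_2^*xc+(1-u)y_2^*y_2=(1-u)c+O(\eta)=c-c_1+O(\eta).
\]
Using this and \eqref{y1}, we find
\[
\ell_1x'=\vep^{-1}y_1^*x\,(c-\ell_2x')+y_1^*y_1=\vep^{-1}y_1^*xc_1+y_1^*y_1+O(\eta)=c_1+O(\eta).
\]
Thus $\ell=\ell_1+\ell_2$ satisfies $\ell x'=c+O(\eta)$. For small $\eta$ this proves \eqref{goal}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T:large}.]
Put $k=10st$, so that $B=B_{(k)}$. Take a composition series of $A$ with locally subhomogeneous quotients. Each such quotient $A'$ satisfies $\tsr(A')\leq s$ and $A'=A'_{(k)}$. By Proposition \ref{P:large}, $A'\ot B$ has $(P_2)$. Lemma \ref{L:P}(a) now gives $\tsr(A\ot B)\leq2$.
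\end{proof}

\section{Proof of Theorem \ref{T:main} and an example}\label{S:MT}

Section \ref{S:comm} covers the case in which one factor has only small representations, and Section \ref{S:large} the case in which both have only large ones. In each case we obtained $(P_{s+t})$ and not merely a bound on the stable rank. This is what allows the cases to be joined without loss.

\begin{proof}[\bf Proof of Theorem \ref{T:main}.]
We may assume that $s=\tsr(A)$ and $t=\tsr(B)$ are finite. We show that $A\ot B$ has $(P_{s+t})$. The quotients in a composition series of $A$ have stable rank at most $s$. So, by Lemma \ref{L:P}(a), it suffices to treat a locally subhomogeneous algebra $A$ with $\tsr(A)\leq s$. With $k=10st$, consider the chain of ideals
\[
0\subset A_{(k)}\ot B_{(k)}\subset A_{(k)}\ot B\subset A\ot B .
\]
Its successive quotients are
\[
A_{(k)}\ot B_{(k)},\qquad A_{(k)}\ot(B/B_{(k)}),\qquad (A/A_{(k)})\ot B .
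\]
The first has $(P_{s+t})$ by Proposition \ref{P:large}. Each of the other two has a subhomogeneous factor, and so has $(P_{s+t})$ by Corollary \ref{C:subhom} and Theorem \ref{T:perm}(a). One more application of Lemma \ref{L:P}(a) completes the proof.
\end{proof}

The hypothesis on $A$ cannot simply be omitted. The substance of the following example is due to \cite{OAI26}. That preprint is used nowhere else in our arguments.

\begin{example}\label{E:counter}
According to \cite{OAI26}, there is a unital stably finite algebra $D$ such that $D\ot C^*_r(\mathbb F_2)$ is properly infinite. Like every unital stably finite algebra, $D$ admits a unital $*$-homomorphism into a finite $AW^*$-algebra $N$ \cite{H81}. Each element of $N$ is the product of a unitary and a positive element, so $\tsr(N)=1$. Also $\tsr(C^*_r(\mathbb F_2))=1$, by \cite{DHR97}. However, $N\ot C^*_r(\mathbb F_2)$ receives a unital $*$-homomorphism from a properly infinite algebra, and so it contains two isometries with orthogonal ranges. Its stable rank is therefore infinite \cite[Proposition 6.5]{R83}.
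\end{example}

We do not know whether \eqref{Q2} holds whenever one of the two factors is nuclear.

\begin{thebibliography}{99}

\bibitem{Bl04}
B. Blackadar, The stable rank of full corners in $C^*$-algebras, {\em Proc. Amer. Math. Soc.} {\bf 132} (2004), 2945--2950.

\bibitem{B16}
L.G. Brown, On higher real and stable ranks for CCR $C^*$-algebras, {\em Trans. Amer. Math. Soc.} {\bf 368} (2016), 7461--7475; arXiv:0708.3072.

\bibitem{BP09}
L.G. Brown and G.K. Pedersen, Limits and $C^*$-algebras of low rank or dimension, {\em J. Operator Theory} {\bf 61} (2009), 381--417.

\bibitem{CL86}
G. Corach and A.R. Larotonda, A stabilization theorem for Banach algebras, {\em J. Algebra} {\bf 101} (1986), 433--449.

\bibitem{DHR97}
K. Dykema, U. Haagerup and M. R{\o}rdam, The stable rank of some free product $C^*$-algebras, {\em Duke Math. J.} {\bf 90} (1997), 95--121.

\bibitem{F61}
J.M.G. Fell, The structure of algebras of operator fields, {\em Acta Math.} {\bf 106} (1961), 233--280.

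\bibitem{H81}
D. Handelman, Homomorphisms of $C^*$ algebras to finite $AW^*$ algebras, {\em Michigan Math. J.} {\bf 28} (1981), 229--240.

\bibitem{HR13}
S. ter Horst and A.C.M. Ran, Equivalence after extension and matricial coupling coincide with Schur coupling, on separable Hilbert spaces, {\em Linear Algebra Appl.} {\bf 439} (2013), 793--805.

\bibitem{L97}
T.A. Loring, {\em Lifting solutions to perturbing problems in $C^*$-algebras}, Fields Institute Monographs {\bf 8}, Amer. Math. Soc., Providence, 1997.

\bibitem{NOP01}
M. Nagisa, H. Osaka and N.C. Phillips, Ranks of algebras of continuous $C^*$-algebra valued functions, {\em Canad. J. Math.} {\bf 53} (2001), 979--1030.

\bibitem{NW06}
P.W. Ng and W. Winter, A note on subhomogeneous $C^*$-algebras, {\em C. R. Math. Acad. Sci. Soc. R. Can.} {\bf 28} (2006), 91--96.

\bibitem{N86}
V. Nistor, Stable range for tensor products of extensions of $\mathcal K$ by $C(X)$, {\em J. Operator Theory} {\bf 16} (1986), 387--396.

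\bibitem{OAI26}
OpenAI, A counterexample to Kaplansky's quasitrace conjecture and failure of tensor-product stable finiteness, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{O08}
H. Osaka, Stable rank for inclusions of $C^*$-algebras, arXiv:0708.4045.

\bibitem{P79}
G.K. Pedersen, {\em $C^*$-algebras and their automorphism groups}, Academic Press, London, 1979.

\bibitem{R83}
M.A. Rieffel, Dimension and stable rank in the $K$-theory of $C^*$-algebras, {\em Proc. London Math. Soc.} (3) {\bf 46} (1983), 301--333.

\bibitem{R87}
M.A. Rieffel, The homotopy groups of the unitary groups of non-commutative tori, {\em J. Operator Theory} {\bf 17} (1987), 237--254.

\bibitem{V99}
J. Villadsen, On the stable rank of simple $C^*$-algebras, {\em J. Amer. Math. Soc.} {\bf 12} (1999), 1091--1102.

\end{thebibliography}

\end{document}
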